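\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\O}{{\mathcal O}}
\renewcommand{\phi}{\varphi}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ra}{\rightarrow}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Res}{\operatorname*{Res}}
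\newcommand{\demo}{\noindent {\sc Proof.}\;}

\begin{document}
\title{Counting the polar polyhedra of ternary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parbox{12cm}{\small
{\sc Abstract.}
We find a closed formula for the number of expressions of a general ternary
$d$-ic as a sum of $(d+1)(d+2)/6$ powers of linear forms, for every $d$ prime
to $3$, and we determine its asymptotic behaviour. The same formula gives the
degree of every secant variety of every Veronese surface. It is deduced from a
localization formula for systems of $r$ ternary forms, which holds in all
degrees for $r\le 2$, and in an explicit range for larger $r$.}

\bigskip

\section{Introduction}
A ternary quintic has $21$ coefficients, and so do seven linear forms. One
therefore expects a general quintic to have finitely many expressions
\[ F=L_1^5+\dots+L_7^5, \]
and by a theorem of Hilbert it has exactly one, up to order and roots of unity.
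The parameters match in the same way whenever the degree $d$ is prime to $3$.
A general septic is a sum of $12$ powers in $5$ ways, and a general octic is a
sum of $15$ powers in $16$ ways (see \cite{RS}). For larger $d$ the expression
is never unique \cite{GM}, but as far as we know the number has not been
determined in any further case. Numerical homotopy produces $320$ expressions
for $d=10$ and $2016$ for $d=11$; these are lower bounds, which are expected
to be sharp \cite{HOOS}.

More generally, a polar $s$-hedron of $r$ forms of degree $d$ in $n+1$
variables is a set of $s$ linear forms, taken up to scalars, whose $d$-th
powers span a space containing all the $r$ forms. Chipalkatti \cite{Ch} counted
them for several quadruples $(n,d,r,s)$, each by an argument adapted to the
case, and posed the general enumerative problem. Further cases, many of them
numerical, are in \cite{AGMO,ABC}. Here we give a uniform method for $n=2$.

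\subsection{A Summary of Results}
Throughout the paper,
\[ N=\binom{d+2}{2},\qquad D=d+3,\qquad \gamma=d+6,\qquad m=D^2-4s+2 . \]
Consider the classical series $\Pi=\prod_{n\ge1}(1-q^n)$ and
\[ \begin{aligned}
\theta(y)&=(1-y)\prod_{n\ge 1}\frac{(1-q^ny)(1-q^n/y)}{(1-q^n)^2},\\
\wp(y)&=\frac1{12}+\frac{y}{(1-y)^2}+\sum_{n,j\ge1}n\,q^{nj}(y^n+y^{-n}-2).
\end{aligned} \]
A prime will denote $y\,\partial/\partial y$ at fixed $q$. After the
substitution $q=py^2$, each of $\Pi,\theta,\wp'/y,\wp''/y$ is a unit in
$\Z[[p,y]]$. Let
\[ G=\Pi^{27}\,\theta^{\gamma^2}\,(\wp'/y)^{m}\,(\wp''/y)^{3s-N-1}. \]
Our main result (Theorem \ref{thm.closed}) concerns the following sum of
coefficients of $G$:
\begin{equation}\label{main}
\sum_{0\le k<D/2}(-1)^{s+k}\,\big[\,p^{k(k+3)/2}\,y^{s-k(D-k)}\,\big]\,G .
\end{equation}
If $3s=N$, this is the number of polar $s$-hedra of a general ternary $d$-ic.
If $3s<N$, it is the degree of the $s$-th secant variety of the $d$-th Veronese
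surface, except that for $(d,s)=(6,9)$ it is twice the degree. In the first
case we get the following values.
\[ \begin{array}{c|cccccc}
d&5&7&8&10&11&13\\ \hline
s&7&12&15&22&26&35\\
\text{number}&1&5&16&320&2016&158697
\end{array} \]
We also show (Theorem \ref{thm.asym}) that the number is asymptotic to
\[ 3^5\cdot 2^{(d+1)(d+2)/6}\,(\sqrt3-1)^{3d+18}. \]

When $s\le d+1$, the degree of the secant variety is a Segre number on the
Hilbert scheme of points. It was computed for $s\le 8$ in \cite{ES}, and is
given by Lehn's formula, proved in \cite{Vo,MOP}. In that range only $k=0$
contributes to (\ref{main}). But $s$ runs up to about $d^2/6$, and for
$s>d+1$ there are schemes which fail to impose independent conditions on
$d$-ics. The terms with $k>0$ correct for these. A general formula for such
degrees is asked for in \cite{BDHM}.

For systems of $r$ forms, Theorem \ref{thm.loc} expresses the answer as a
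finite sum of tautological integrals. It covers all pencils, as well as the
cases $(2,3,3,6)$, $(2,4,3,9)$, $(2,3,8,8)$ treated in \cite{Ch} and the case
$(2,4,4,10)$ left open there.

The idea is to make the secant map proper by allowing the ideal sheaf of the
polyhedron to acquire torsion. Properness is proved by elementary modifications
in the manner of Langton, combined with Bogomolov's inequality as in Reider's
method (see \cite{HL} for these tools). For $r=1$, the fibre over the zero form
is a variant of Mochizuki's master space \cite{Mo}. This lets us use the work
of G\"ottsche, Nakajima and Yoshioka \cite{GNY} on instanton counting to
evaluate the integrals.

\section{Preliminaries}
We work over $\C$. Let $R$ be the coordinate ring of $\P^2$, and identify the
space $S_d$ of ternary $d$-ics with $R_d^*$ by apolarity. Write
$\chi(j)=(j+1)(j+2)/2$, and $|W|$ for the length of a finite scheme $W$.

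Let $\YY^\circ$ be the vector bundle over $\Hilb^s(\P^2)$ whose fibre over $Z$
is $\Hom(H^0(\O_Z(d)),\C^r)$. It is smooth and irreducible of dimension
$(r+2)s$. Restriction to $R_d$ gives the secant map
\[ \pi^\circ:\YY^\circ\ra S_d^{\,r}. \]
If $Z=\{L_1,\dots,L_s\}$ is reduced, its fibre maps onto the $r$-tuples in the
span of the $L_i^d$. Hence the closure $\Sigma$ of the image is the cone over
the $s$-th secant variety of $\P^{r-1}\times\P^2$, embedded by $\O(1,d)$.

\begin{Definition}\sl
Let $\delta(d,r,s)=\deg\pi^\circ\cdot\deg\Sigma$ if
$\pi^\circ:\YY^\circ\ra\Sigma$ is generically finite, and $\delta(d,r,s)=0$
otherwise.
\end{Definition}

Suppose $(r+2)s=rN$. A general fibre of $\pi^\circ$ then lies over any
prescribed dense open subset of the Hilbert scheme, for instance over the
reduced schemes with generic Betti numbers. Thus $\delta$ is the number of
polar $s$-hedra of $r$ general forms, also in the sense of \cite{Ch}. If $r=1$
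and $3s<N$, then $\deg\pi^\circ=1$ except for $(d,s)=(6,9)$, where it is $2$
(see \cite{COV}).

Let $E$ be a sheaf on $\P^2$ with $\ch(E)=(1,0,-s)$ and with no subsheaf of
dimension zero. It has a locally free resolution of length one, whose maximal
minors give a canonical map $E\ra\det E$. We always fix a trivialization of
$\det E$, and write the map as
\[ \phi:E\ra\O . \]
Its kernel is the torsion subsheaf $T$. Its image is $f I_W\simeq I_W(-k)$,
where $W$ is finite, $k=c_1(T)$, and $f\in R_k$ defines the support of $T$ with
multiplicities. By Cramer's rule, local sections of $E$ satisfy
\begin{equation}\label{cramer} \phi(x_1)\,x_2=\phi(x_2)\,x_1 . \end{equation}
In particular $f$ annihilates $T$.

Let $\O_E$ be the complex $[E\ra\O]$ in degrees $-1,0$, and let
$M(E)={\mathbb H}^0(\O_E(d))$. If $k<D$, then $H^2(E(d))=0$. So $M(E)$ is the
top cohomology of $\O_E(d)$, and commutes with base change. There is an exact
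sequence
\begin{equation}\label{ME} R_d\ra M(E)\ra H^1(E(d))\ra0, \end{equation}
and $M(E)^*=\Hom(\O_E(D),\O[2])$ by Serre duality. For $E=I_Z$ we have
$M(E)=H^0(\O_Z(d))$.

\section{A proper model of the secant map}
Consider a pair $(E,\psi)$, with $E$ as above and $\psi:M(E)\ra\C^r$ linear.
Let $\pi(E,\psi)\in S_d^{\,r}$ be the restriction of $\psi$ to $R_d$. For a
subsheaf $T'\subseteq T$, the map $T'[1]\ra\O_E$ allows us to restrict $\psi$
to $H^1(T'(d))$. For $T'=T$ this restriction is the class of an extension
\[ 0\ra\O^r\ra\GG\ra T(D)\ra0 . \]

\begin{Definition}\sl
The pair is stable if $k<D/2$, and $\psi$ is nonzero on $H^1(T'(d))$ for every
nonzero $T'\subseteq T$.
\end{Definition}

The second condition says that $\GG$ is torsion-free. Saturating the flag
$\O\subset\O^2\subset\dots\subset\O^r$ then gives a filtration of $\GG$ with
quotients
\begin{equation}\label{filt}
I_{Y_1}(k_1),\dots,I_{Y_r}(k_r),\qquad k_i\ge0,\quad\textstyle\sum k_i=k,
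\end{equation}
each with a nonzero section. Comparing second Chern classes,
\begin{equation}\label{c2}
s=|W|+k(D-k)+c_2(\GG),\qquad c_2(\GG)=\sum|Y_i|+\sum_{i<j}k_ik_j .
\end{equation}

\begin{Lemma}\sl
Stable pairs form an algebraic space $\YY$ of finite type, containing
$\YY^\circ$ as the open subset $k=0$. It has a perfect obstruction theory,
unobstructed on $\YY^\circ$, with virtual tangent space
$1-\chi(E,E)+\chi(\O_E(d))^*\otimes\C^r$.
\end{Lemma}
\demo The integer $k$ is upper semicontinuous. The map $\psi$ gives $r$
sections of ${\mathcal E}xt^2(\O_E(D),\O)={\mathcal E}xt^1(E(D),\O)$, a sheaf
which commutes with base change. Away from $W$ their cokernel is
${\mathcal E}xt^1(\GG,\O)$. So $\GG$ is torsion-free iff the cokernel has
finite support, and stability is open. Boundedness follows from (\ref{filt})
and (\ref{c2}).

An automorphism preserving $\phi$ is $1+\xi$ with $\xi:E\ra T$. If it preserves
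$\psi$, then the pullback of $\GG$ along $\xi$ splits, so $\xi$ lifts to
$E(D)\ra\GG$. The lift factors through $I_W(D-k)$, and it vanishes by
(\ref{filt}) since $D-k>k$. Hence $\YY$ is an algebraic space.

The derived stack of sheaves with trivialized determinant has tangent complex
$R\Hom(E,E)_0[1]$, see \cite{STV}. The map $\phi$ is defined over it. Indeed,
it is pulled back from the smooth stack of two-term complexes of rank one,
where it is the map from the universal (torsion-free) cokernel to its double
dual. Now $\YY$ is the truncation of an open subset in the total space of
$R\Gamma(\O_E(d))^*\otimes\C^r$. Both complexes lie in degrees $\le1$, and both
are concentrated in degree $0$ if $E=I_Z$. \qed

\begin{Proposition}\label{prop.proper}\sl
If $4s<D^2$, then $\pi:\YY\ra S_d^{\,r}$ is proper.
\end{Proposition}
\demo Let $\oo$ be a discrete valuation ring over $\C$, with uniformizer
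$\varpi$ and fraction field $K$, and let $X=\P^2_\oo$. Take a stable pair
$(E_K,\psi)$ over $K$ whose image under $\pi$ has coefficients in $\oo$. We
must show that it extends uniquely over $\oo$.

By a \emph{lattice} we mean a coherent $\O_X$-submodule $E\subset E_K$ with
generic fibre $E_K$, such that $\phi(E)$ is contained in $\O_X$ but not in
$\varpi\O_X$. Looking at the generic point of the closed fibre, one sees that
the trivialization of $\det E_K$ then extends to $\det E$. Let
$E_0=E/\varpi E$, and let $k(E)$ be the degree of the divisorial part of the
ideal $\phi(E_0)$. It cannot increase when $E$ is enlarged. There is a lattice
with $k(E)<D/2$: choose one with $\phi(E)=\phi(E_K)\cap\O_X$.

Say that $\psi$ is \emph{integral} on $E$ if it maps
$M(E)={\mathbb H}^0(X,\O_E(d))$ into $\oo^r$. This property passes to smaller
lattices. If it holds and $k(E)<D/2$, then $\psi$ has a reduction $\psi_0$ on
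$M(E_0)$.

\smallskip
\noindent{\bf Step 1.} {\sl In this situation, $(E_0,\psi_0)$ is stable iff $E$
is maximal among the lattices on which $\psi$ is integral.}

For a torsion subsheaf $T'\subseteq E_0$, let $E^+$ be the lattice such that
$\varpi E^+$ is the preimage of $T'$ in $E$. Every lattice strictly larger than
$E$ contains such an $E^+$ with $T'\neq0$. The map $M(E^+)\ra H^1(T'(d))$ is
onto, since $H^2(E(d))=0$. Multiplication by $\varpi$ followed by reduction is
a map $\O_{E^+}\ra\O_{E_0}$, and it equals the composite
$\O_{E^+}\ra T'[1]\ra\O_{E_0}$. Hence $\psi$ is integral on $E^+$ iff $\psi_0$
vanishes on $H^1(T'(d))$. This proves the claim. In particular, maximality
excludes subsheaves of dimension zero.

\smallskip
\noindent{\bf Step 2.} {\sl Uniqueness.}

Let $E_1,E_2$ be two stable extensions. By (\ref{cramer}) we have
$\phi(E_1)\phi(E_2)\subseteq\phi(E_1\cap E_2)$. So $k(E_1\cap E_2)<D$, and
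$H^2((E_1\cap E_2)(d))=0$. By the Mayer--Vietoris sequence,
$M(E_1)\oplus M(E_2)$ maps onto $M(E_1+E_2)$. Thus $\psi$ is integral on
$E_1+E_2$, and $E_1=E_2$ by Step 1.

\smallskip
\noindent{\bf Step 3.} {\sl An increasing chain of lattices $E^{(i)}$, on which
a fixed multiple $\varpi^n\psi$ is integral, is stationary.}

The ideals $\phi(E^{(i)})$ are stationary, so consider the kernels $T^{(i)}$ of
$\phi$. By relative duality,
\[ \Ext^1_X(T^{(i)}(D),\O_X)=\Hom(H^1(T^{(i)}(d)),\oo). \]
Hence $\varpi^n\psi$ defines an increasing chain of extensions $\GG^{(i)}$ of
$T^{(i)}(D)$ by $\O_X^r$. They are flat over $\oo$ with torsion-free generic
fibre, hence torsion-free. Scale $f$ to have coefficients in $\oo$. It
annihilates each $T^{(i)}$, so all the $\GG^{(i)}$ lie in the coherent sheaf
$\O_X(\operatorname{div}f)^r$. The claim follows.

\smallskip
\noindent{\bf Step 4.} {\sl Existence.}

Let $n\ge0$ be minimal such that $\varpi^n\psi$ is integral on some lattice $E$
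with $k(E)<D/2$. By Steps 1 and 3 we may assume that the reduction
$(E_0,\psi_0)$ of $(E,\varpi^n\psi)$ is stable. Suppose $n>0$. Then $\psi_0$
vanishes on $R_d$, so by (\ref{ME}) it defines an extension
\begin{equation}\label{FF} 0\ra\O^r\ra\FF\ra E_0(D)\ra0 . \end{equation}
Here $\FF$ is also an extension of $I_W(D-k)$ by $\GG$. By (\ref{filt}), it is
torsion-free and its Harder--Narasimhan factors have degrees $d_j\ge0$, with
$\sum d_j=D$. Let $\rho_j$ be their ranks, the first factor having the largest
slope. By Bogomolov's inequality,
\[ \frac{D^2}{4}<\frac{D^2}{2}-s=\ch_2(\FF)\le\sum_j\frac{d_j^2}{2\rho_j}
\le\frac{d_1}{\rho_1}\cdot\frac D2 . \]
Hence the first factor $L\subset\FF$ has slope $>D/2$, and so it has rank one.
It cannot lie in $\GG$, so it injects into $I_W(D-k)$.

Let $E^-\subset E$ be the preimage of $L(-D)\subset E_0$. This is a lattice
with $k(E^-)=D-d_1<D/2$. Since (\ref{FF}) splits over $L$, the functional
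$\psi_0$ vanishes on the image of $H^1(E^-(d))$. Therefore $\varpi^{n-1}\psi$
is integral on $E^-$, contrary to the choice of $n$. \qed

\section{Localization}
We will use the following hypothesis.
\begin{equation}\tag{H}
\begin{gathered}
4s<D^2,\quad\text{and}\quad (r+2)(k-1)<2D\\
\text{for every integer $k$ with $1\le k<D/2$ and $k(D-k)\le s$.}
\end{gathered}
\end{equation}
If $r\le2$, it holds for all $d$ and all $s\le rN/(r+2)$.

\begin{Lemma}\label{lem.boundary}\sl
Under {\rm(H)}, the set $\pi(\YY\setminus\YY^\circ)$ has dimension less than
$(r+2)s$.
\end{Lemma}
\demo Take a stable pair with $k\ge1$, and let $\KK=\GG^*\subset\O^r$. This is
a vector bundle, and the inclusion has determinant $f$. The composite
$\O_E(D)\ra\O^r[2]\ra\GG[2]$ vanishes on $T(D)[1]$. So it factors through
$(\O/\phi(E))(D)$, and vanishes on $\phi(E)(D)$. By Serre duality,
$\pi(E,\psi)$ annihilates $\Hom(\GG,\phi(E)(d))\subseteq R_d^{\,r}$. In
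particular it annihilates $fV$, where
\[ V=H^0(\KK\otimes I_W(d-k))\subseteq R_{d-k}^{\,r}. \]
The space $fV$ depends only on $W$ and $\KK\subset\O^r$. We count the
parameters in these data.

Let $\KK_i=\KK\cap\O^i$. Changing the notation of (\ref{filt}), write the ideal
$\KK_i/\KK_{i-1}$ as $f_iI_{Y_i}$ with $\deg f_i=k_i$. Put $n=\sum|Y_i|$ and
$e=\sum_{j<i}k_jk_i$. Since $c_2(\GG)\ge c_2(\KK)=n+e$, formula (\ref{c2}) gives
\begin{equation}\label{ineq} s\ge|W|+n+e+k(D-k). \end{equation}
Given $\KK_{i-1}$, $f_i$ and $Y_i$, the sheaf $\KK_i$ is determined by a map
from $I_{Y_i}(-k_i)$ to ${\mathcal P}=\O^{i-1}/\KK_{i-1}$. The torsion sheaf
${\mathcal P}\subseteq\O^r/\KK$ has no subsheaf of dimension zero. By
Riemann--Roch and duality,
\[ \dim\Ext^1(\O_{Y_i},{\mathcal P})=\dim\Hom({\mathcal P},\O_{Y_i})
\le(i-1)|Y_i| . \]
Moreover $h^0({\mathcal P}(k_i))\le\sum_{j<i}\big(k_j(k_i+1)+|Y_j|\big)$. The
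sum of these two numbers bounds the dimension of the space of maps. Adding the
parameters for $f_i$, $Y_i$ and $W$, we find that $(\KK,W)$ depends on at most
\[ \sum_i\frac{k_i(k_i+3)}2+e+(r-1)k+(r+1)n+2|W| \]
parameters. Since $k+k_i<D$, we have $H^2(\KK(d-k))=0$, and hence
\[ rN-\dim V\le\sum_i\Big((k+k_i)D-\frac{(k+k_i)(k+k_i+3)}2\Big)+n+r|W| . \]
The sum of the last two bounds is
\[ (r+2)(n+|W|)+e+(r+1)kD-\tfrac12(r+2)k(k+1). \]
By (\ref{ineq}) this is at most $(r+2)s-k\big(D-\frac12(r+2)(k-1)\big)$, and
(H) applies. \qed

\smallskip
Let $t_1,\dots,t_r,h_1,\dots,h_r$ be variables. Consider all sequences of
nonnegative integers $k_0,\dots,k_r,n_0,\dots,n_r$ such that
\begin{equation}\label{index}
\sum_{i=0}^r k_i=D,\qquad k_0>D/2,\qquad
\sum_{i=0}^r n_i+\sum_{0\le i<j\le r}k_ik_j=s .
\end{equation}
Let ${\mathcal H}=\prod_{i=0}^r\Hilb^{n_i}(\P^2)$, with universal ideals
${\mathcal I}_i$. Writing $e^a$ for a line of weight $a$, put
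\[ \FF_0={\mathcal I}_0(k_0)\,e^{-h_1-\dots-h_r},\qquad
\FF_i={\mathcal I}_i(k_i)\,e^{t_i+h_i}\quad(1\le i\le r). \]
Below, Euler characteristics are taken along $\P^2$, so that they are
$K$-classes on ${\mathcal H}$, and $\Eu$ is the equivariant Euler class. The
residue is the coefficient of $(h_1\cdots h_r)^{-1}$ in the expansion at $h=0$.

\begin{Theorem}\label{thm.loc}\sl
Assume {\rm(H)}. Then the sum
\[ P(t)=\sum\ \Res_{h=0}\int_{\mathcal H}
\frac{\prod_{i\ne j}\Eu\big(\chi(\FF_i,\FF_j)\big)}
{\prod_{i=0}^r\prod_{j=1}^r\Eu\big(\chi(\FF_i)\,e^{-t_j}\big)}, \]
taken over the solutions of {\rm(\ref{index})}, is a homogeneous polynomial of
degree $rN-(r+2)s$, and $\delta(d,r,s)=P(1,\dots,1)$. In particular, if
$(r+2)s=rN$, then $P$ is the number of polar $s$-hedra of $r$ general ternary
$d$-ics.
\end{Theorem}
\demo Let $(\C^*)^r$ scale the components of $\psi$, with weights $t_i$. The
class $[\YY]^{\rm vir}$ differs from that of the closure of $\YY^\circ$ by a
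class supported on $\YY\setminus\YY^\circ$. By Proposition \ref{prop.proper}
and Lemma \ref{lem.boundary}, the equivariant pushforward
$\pi_*[\YY]^{\rm vir}$ is $\deg\pi^\circ\cdot[\Sigma]$, or zero if $\pi^\circ$
is not generically finite. It is therefore a polynomial in $t$ of the stated
degree, with value $\delta$ at $(1,\dots,1)$. By virtual localization, in the
form proved in \cite{AKLPR}, this polynomial equals
\[ (t_1\cdots t_r)^N\int_{[\YY^{\rm fix}]^{\rm vir}}
\Eu({\mathcal N}^{\rm vir})^{-1}, \]
where ${\mathcal N}^{\rm vir}$ is the virtual normal bundle.

On the fixed locus $\pi=0$. So $\psi$ is an equivariant extension $\FF$ of
$E(D)$ by $\bigoplus\O\,e^{t_i}$, as in (\ref{FF}). It is torsion-free, and at
the generic point of $\P^2$ it has the distinct weights $0,t_1,\dots,t_r$.
Hence it splits into weight spaces $I_{Y_i}(k_i)$ of rank one, and those with
$i\ge1$ carry nonzero sections. Conversely, every such sum satisfying
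(\ref{index}) gives a stable pair. This description is valid in families. Thus
the fixed locus is the disjoint union of the zero schemes of the tautological
sections of
\[ \bigoplus_{i\ge1}\O(k_i)^{[n_i]}\,e^{h_i}\quad\text{on}\quad
{\mathcal H}\times\prod_{i\ge1}\P R_{k_i}, \]
where $h_i$ is now the hyperplane class. The universal $\FF$ is
$\bigoplus\FF_i$, the twist of $\FF_0$ being forced by the trivialization of
$\det E$.

Put ${\mathbf t}=\sum e^{t_i}$. Using $E(D)=\FF-{\mathbf t}\,\O$ and
$\chi(E(d))^*=\chi(E(D),\O)$, the virtual tangent space becomes
\[ {\mathbf t}\,S_d+1-\chi(\FF,\FF)+{\mathbf t}^*\chi(\FF). \]
Its fixed part is the virtual tangent space of the zero scheme above. The
virtual class of a projective scheme depends only on this $K$-class \cite{Si},
so it is the localized Euler class of the displayed bundle. Integration against
it is the residue of the factors
\[ \Eu\big(\chi(\FF_i)e^{-t_i}\big)^{-1}
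=h_i^{-\chi(k_i)}\Eu\big(\O(k_i)^{[n_i]}e^{h_i}\big). \]
The term ${\mathbf t}\,S_d$ cancels $(t_1\cdots t_r)^N$, and the rest of the
moving part gives the remaining factors. \qed

\smallskip
Bott's formula turns each of these integrals into a finite sum over monomial
ideals, as in \cite{ES}.

\section{The case of a single form}
\begin{Theorem}\label{thm.closed}\sl
If $3s\le N$, then $\delta(d,1,s)$ is given by {\rm(\ref{main})}.
\end{Theorem}
The proof occupies \S\ref{sub.Z}--\S\ref{sub.end}. Lemmas \ref{lem.theta} and
\ref{lem.inverse} amount to the Seiberg--Witten solution obtained in
\cite{GNY}. We derive them from the blow-up formula, in order to have them in
the normalization that we need.

\subsection{}\label{sub.Z}
Let $\ve_1,\ve_2$ be the tangent weights of $\C^2$, and $\ve=\ve_1+\ve_2$. For
monomial subschemes $Y,W\subset\C^2$ of finite length, put
${\mathcal J}=I_Ye^h\oplus I_We^b$ and ${\mathcal J}_0=\O e^h\oplus\O e^b$.
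Nekrasov's partition function of rank two with one matter field is
\[ Z(\ve_1,\ve_2;h,b;Q)=\sum_{Y,W}Q^{|Y|+|W|}\,
\frac{\Eu\big(H^0({\mathcal J}_0/{\mathcal J})\,e^{-\ve/2}\big)}
{\Eu\big(\chi({\mathcal J}_0,{\mathcal J}_0)-\chi({\mathcal J},{\mathcal J})\big)}. \]
(Compared with \cite{GNY}, $Q=\Lambda^3$ and the mass is absorbed into $h,b$.)
Let $\nu_0=b-h$, and define
\[ \lambda_n(u)=\prod_{\substack{i,j\ge1\\ i+j\le n}}(u+i\ve_1+j\ve_2)
\prod_{\substack{i,j\ge0\\ i+j<-n}}(u-i\ve_1-j\ve_2). \]
For $c=0,1$, the partition function of the blown-up plane is
\[ \widehat Z_c=\sum_{n_1+n_2=c}Q^{-n_1n_2}\,
\frac{\lambda_{n_1}(h-\frac\ve2)\,\lambda_{n_2}(b-\frac\ve2)}
{\lambda_{l}(\nu_0)\,\lambda_{-l}(-\nu_0)}\;
e^{x(l\nu_0/2+l^2\ve/4)}\,Z^{(1)}Z^{(2)}, \]
where $l=n_2-n_1$ and
\[ Z^{(j)}=Z\big(\ve_j,\ \ve-2\ve_j;\ h+(n_1-\tfrac12)\ve_j,\
b+(n_2-\tfrac12)\ve_j;\ Qe^{x\ve_j}\big). \]
We quote the following result from \cite{GNY}. It rests on the vanishing
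theorems of \cite[\S2]{NY}.

\begin{Theorem}[G\"ottsche, Nakajima, Yoshioka]\sl
We have
\[ \widehat Z_0=(1+O(x^3))\,Z,\qquad \widehat Z_1=(-x+O(x^2))\,Z . \]
Moreover $\ve_1\ve_2\log Z$ is regular at $\ve_1=\ve_2=0$, and has the form
\[ \Phi+\ve_1\ve_2A+\ve^2B+(\text{terms of order $\ge3$ in }\ve_1,\ve_2). \]
\end{Theorem}

The series $\Phi,A,B$ lie in $Q\,\C[h,b,\nu_0^{-1}][[Q]]$. They are homogeneous
of degrees $2,0,0$, where $h,b$ have degree $1$ and $Q$ has degree $3$. Put
$t=-h-b$, $\ell=\log Q$ and $\partial_a=\partial_h-\partial_b$, and denote
derivatives of $\Phi$ by subscripts. Define $y_0=Qb/\nu_0^4$,
$q_0=Q^2hb/\nu_0^8$, and
\[ \nu=\nu_0+\Phi_{a\ell},\qquad y=y_0\,e^{\Phi_{ab}},\qquad
q=q_0\,e^{-\Phi_{aa}},\qquad p=q/y^2 . \]
Up to units of $\C[[h/t,Q/t^3]]$, the series $p,y,\nu$ are equal to
$h/t,\,Q/t^3,\,t$. So they form another system of coordinates. Finally let
$L=\log(\theta/\sqrt y)$ and $w=-L''$. Then $\wp=w+\epsilon_q$, where
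$\epsilon_q$ depends only on $q$.

\begin{Lemma}\label{lem.theta}\sl
The following identities hold:
\begin{gather*}
e^{A-B}=\frac{\nu_0}{\nu}\Big(\frac{q_0}q\Big)^{1/8}\Pi^{-3},\qquad
e^{A+B}=\Big(\frac{q_0}q\Big)^{1/24}\Pi^{-1},\\
e^{\Phi_{bb}/2}=\theta\,\frac{\nu_0}{\nu}\Big(\frac{y_0}y\Big)^{1/2},\qquad
h+\Phi_{b\ell}=\nu L'-\frac t2,\qquad \Phi_{\ell\ell}=-\nu^2w .
\end{gather*}
\end{Lemma}
\demo Let
$V=(n_1-\frac12)\partial_h+(n_2-\frac12)\partial_b+x\,\partial_\ell$. By
Taylor's formula, to first order in $\ve_1,\ve_2$ we have
\[ \log\frac{Z^{(1)}Z^{(2)}}Z=-\tfrac12V^2\Phi+A-B
+\ve\big(-\tfrac16V^3\Phi+V(A+B)+C\big), \]
with $C$ independent of $n_1,n_2$. To the same order,
\[ \lambda_n(u)=u^{n(n-1)/2}\Big(1+\frac{n(n^2-1)}{6u}\,\ve\Big). \]

For $c=1$, put $n_1=\alpha+\frac12$. The rational factor in $\widehat Z_1$ is
\[ (-1)^{\alpha-1/2}\,\nu_0^{-1}q_0^{\alpha^2/2-1/8}
\Big(1+\ve\Big(\frac{\alpha^3}6-\frac\alpha{24}\Big)\partial_a\log q_0\Big). \]
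Recall Jacobi's identity
$\sum(-1)^{\alpha-1/2}\alpha\,q^{\alpha^2/2}=q^{1/8}\Pi^3$, where $\alpha$ runs
over $\Z+\frac12$. The coefficient of $x$ at $\ve_1=\ve_2=0$ now gives the
first formula. The coefficient of $\ve$ at $x=0$ gives
\[ \partial_a\big(A+B+\log\Pi+\tfrac1{24}\log(q/q_0)\big)=0 . \]
The series in brackets vanishes at $Q=0$. Its coefficient of $Q^n$ lies in
$\C[t,\nu_0^{\pm1}]$ and is killed by $\partial_a$, so it is a polynomial in
$t$. Having degree $-3n$, it is zero. This is the second formula.

For $c=0$, put $n_2=n$ and $\ve_1=\ve_2=0$. The rational factor is
$(-1)^nq_0^{n(n+1)/2}y_0^{-n}$. By the triple product identity
$\sum(-1)^nq^{n(n+1)/2}y^{-n}=\Pi^3\theta$ and the first formula,
$\widehat Z_0/Z$ becomes
\[ \theta(ye^{-x\nu})\,\frac{\nu_0}\nu\Big(\frac{y_0}y\Big)^{1/2}
\exp\Big(-\frac{\Phi_{bb}}2+x\Big(\frac{\nu-\nu_0}2+\Phi_{b\ell}\Big)
-\frac{x^2}2\Phi_{\ell\ell}\Big). \]
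Its logarithm is $O(x^3)$, which gives the other three formulae. \qed

\subsection{}
Next we invert the change of coordinates. Let $u=\Phi_\ell-\nu_0^2/4$.

\begin{Lemma}\label{lem.inverse}\sl
We have $Q=\nu^3\wp'$, $\;t=-\nu\wp''/\wp'$ and $u=-3\nu^2\wp$. On $t=1$,
\[ dh\wedge\frac{dQ}Q=-\frac{\nu^8q\,\Pi^{24}}{Q^2}\;
\frac{dp}p\wedge\frac{dy}y . \]
\end{Lemma}
\demo Differentiating Euler's relation for $\Phi_a$, and using the definitions
of $\nu,y,q$, we get
\begin{equation}\label{euler1}
h\,d\log q+t\,d\log y+\nu\,d\ell=3\,d\nu .
\end{equation}
Let $g=(tL'-h)/\nu$. By Lemma \ref{lem.theta} and Euler's relation for $u$,
\begin{equation}\label{euler2}
du=\nu\,dh-\nu L'dt-\nu^2w\,d\ell,\qquad 2u=-\nu^2(g+3w).
\end{equation}
By homogeneity we may restrict to $\nu=1$. In the coordinates $(q,y)$, let
$\DD=q\partial_q-L'\,y\partial_y$, so that $(\DD\xi)'=\DD\xi'+w\xi'$ for any
$\xi$. Then (\ref{euler1}) says that $\ell'=-t$ and $\DD\ell=g$, and
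(\ref{euler2}) says that
\begin{equation}\label{dg} dg=3\,dw+2t\,dL'-2w\,d\ell . \end{equation}
Evaluating (\ref{dg}) on $y\partial_y$ gives $g'=3w'$. Hence $g=3w+f(q)$ for
some series $f$, and
\begin{equation}\label{pde} \DD t+wt=-3w' . \end{equation}

The heat equation gives $\DD L'=-w'/2$. Differentiating twice and using
$\wp'''=12\wp\wp'$, we get $\DD\log w'=3w+6\epsilon_q$. One more
differentiation shows that $-w''/w'$ also satisfies (\ref{pde}). As elements of
$\C[[p,y]]$, both solutions reduce to $-(1+p)/(1-p)$ at $y=0$. In the
coordinates $(p,y)$, the operator $\DD+w$ is $\frac12y\partial_y$ plus terms
which raise the order in $y$. Hence the solutions agree, i.e., $t=-w''/w'$.

Evaluating (\ref{dg}) on $\DD$ now gives $q\partial_qf=w''-6w^2-2fw$. Since
$\wp''-6\wp^2$ depends only on $q$, this forces $f=6\epsilon_q$. Thus $u=-3\wp$,
and $\ell-\log w'$ is killed by both vector fields. The leading terms show that
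$Q=\wp'$.

For the Jacobian, let $\nu$ vary again. Write
$\wp'^{\,2}=4\wp^3-g_2\wp-g_3$, and put $X=\nu^2\wp$, $G_2=\nu^4g_2$,
$G_3=\nu^6g_3$. Then
\[ X=-u/3,\qquad G_2=12X^2+2tQ,\qquad G_3=4X^3-G_2X-Q^2 . \]
By (\ref{euler2}), it follows that
$dX\wedge dG_2\wedge dG_3=\frac43Q^2\nu\,dh\wedge dt\wedge dQ$. On the other
hand $g_2=E_4/12$ and $g_3=-E_6/216$, so Ramanujan's differential equations for
the Eisenstein series give
\[ dG_2\wedge dG_3=\tfrac43\,\nu^{10}q\,\Pi^{24}\,d\log\nu\wedge d\log q . \]
Since $X'=Q/\nu$, the formula follows on comparing the two. \qed

\subsection{}\label{sub.end}
We can now prove Theorem \ref{thm.closed}. In Theorem \ref{thm.loc} take $r=1$,
$t_1=t$ and $k_1=k$, and twist both sheaves by $e^{-t}$. Their weights become
$h$ and $b=-t-h$. Let $I_k$ be the generating series of the integrals, each
weighted by $Q^{n_0+n_1+k(D-k)}$. Thus
\[ \delta=\sum_{0\le k<D/2}\ \Res_{h=Q=0}\ I_k\,Q^{-s}\,dh\wedge\frac{dQ}Q
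\qquad\text{on } t=1 . \]
By Bott's formula, $I_k$ is its leading term times a product of three copies of
$Z$, one for each torus-fixed point of $\P^2$. If $H$ is the hyperplane class,
then $\ve$ represents $3H$ and $\ve_1\ve_2$ represents $3H^2$. So the arguments
of $Z$ are $h+\alpha H$ and $b+(\gamma-\alpha)H$, where $\alpha=k+\frac32$.
Applying Bott's formula on $\P^2$ to the sum of the three logarithms, we get
\[ I_k=\frac{\nu_0^{\chi(D-2k)}(-\nu_0)^{\chi(2k-D)}}{h^{\chi(k)}\,b^{\chi(D-k)}}
\,Q^{k(D-k)}\exp\big(\tfrac12(\alpha\partial_a+\gamma\partial_b)^2\Phi+3A+9B\big). \]
By Lemma \ref{lem.theta}, the exponential equals
\[ (q/q_0)^{-\chi(k)}\,(y/y_0)^{\gamma(k-D/2)}\,(\nu/\nu_0)^{3-\gamma^2}\,
\theta^{\gamma^2}\Pi^3 . \]
All powers of $h,b,\nu_0$ now cancel. Since $\chi(2k-D)\equiv N+k$ modulo $2$,
\[ I_k=(-1)^{N+k}\,Q^{2+\gamma D/2}\,q^{-\chi(k)}\,y^{\gamma(k-D/2)}\,
\nu^{3-\gamma^2}\theta^{\gamma^2}\Pi^3 . \]
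Multiply by $Q^{-s}$ and the Jacobian, and substitute $Q=\nu^3\wp'$. The
exponent of $\nu$ becomes $N-3s+1$, and $\nu=-\wp'/\wp''$ on $t=1$. Hence
\[ I_k\,Q^{-s}\,dh\wedge\frac{dQ}Q=(-1)^{s+k}\,p^{-k(k+3)/2}\,y^{k(D-k)-s}\,
G\;\frac{dp}p\wedge\frac{dy}y . \]
Since $p/h$ and $y/Q$ are units, the residue may be taken in $(p,y)$. This is
(\ref{main}). \qed

\begin{Remark}\rm
Let $c_k$ be the $k$-th coefficient in (\ref{main}), so that
$\delta=(-1)^s(c_0-c_1+c_2-\cdots)$. We have
\[ G|_{p=0}=\frac{(1+y)^m(1-y)^{11}}{(1+4y+y^2)^{N-3s+1}},\qquad
G|_{y=0}=\frac{(1-p)^m}{(1+p)^{N-3s+1}} . \]
For the quintic, $m=38$, $c_0=741$ and $c_1=\binom{38}2+38+1=742$. This
recovers Hilbert's theorem. The next cases are as follows.
{\small
\[ \begin{array}{r|r|r|r}
d&c_0&c_0-c_1&c_2\\ \hline
7&11131857&5&0\\
8&2519529408&-16&0\\
10&564498958705920&30967704&-30967384\\
11&564783011510405076&155293319583&-155293317567
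\end{array} \]}%
For $d=13$ one finds
\[ c_0-c_1=2368294518688829001,\qquad c_2=-2368294518688987698, \]
so that $\delta=158697=33\cdot4809$. This agrees with the guess in \cite{HOOS}
that $(d-2)(d-4)/3$ divides $\delta$. For $(d,s)=(6,9)$ we get
$30012-29992=20$, which is twice the degree of the catalecticant.
\end{Remark}

\section{Asymptotics}
\begin{Theorem}\label{thm.asym}\sl
Let $d\ra\infty$ through integers prime to $3$, and let $s=N/3$. The number of
polar $s$-hedra of a general ternary $d$-ic is
\[ 3^5\,2^s\,(\sqrt3-1)^{3d+18}\,\Big(1+O\big(d^4(2-\sqrt3)^d\big)\Big). \]
\end{Theorem}
For $d=10,11,13$ the main term is about $320.8$, $2013.7$ and $158674$. The
individual $c_k$ are far larger than their alternating sum. We control the
cancellation by completing the Fourier coefficients of a meromorphic Jacobi
form to a modular object, an idea taken from \cite{Zw,DMZ}.

In this section $q=e^{2\pi i\tau}$ and $y=e^{2\pi iz}$, with
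$T=\operatorname{Im}\tau$ and $z=x+ivT$. The function
\[ \kappa(\tau,z)=|\theta(y^2)/\theta(y)|\;|y|^{-1/2}\,e^{-3\pi Tv^2} \]
is even and doubly periodic in $z$. We begin with an estimate for it.

\begin{Lemma}\label{lem.kappa}\sl
If $T\ge\sqrt3/2$ and $\wp''(y)=0$, then $\kappa<\sqrt2$.
\end{Lemma}
\demo Write $|q|=e^{-l}$ and $|y|=e^{-a}$. Then $l\ge5.44$ and
$|q|\le0.00434$, and we may assume $0\le a\le l/2$. Let $X=y+1/y$ and
$w=2\cosh a$. We have $\kappa^2=|X+2|\,|\Xi|^2e^{-3a^2/l}$, where
\[ \Xi=\prod_{n\ge1}(1+q^ny)(1+q^n/y)(1-q^{2n-1}y^2)(1-q^{2n-1}/y^2). \]
Also $\wp''=\sum_{n\in\Z}U(q^ny)$, where
\[ U(y)=\frac{y(1+4y+y^2)}{(1-y)^4}=\frac{X+4}{(X-2)^2}. \]
Bounding the terms with $n\neq0$, we see that $\wp''=0$ implies
$|U(y)|\le1.68\,|q|w$. If $|y|\ge1/7$, the constant improves to $1.28$.

Case 1. Assume $|y|\le1/7$. Then $|U(y)|\ge0.26\,|y|$, so $|q/y^2|>1/7$. Hence
$\beta=l-2a$ is less than $a$. Now $|(1+y)\,\Xi|\le1.18\,(1+e^{-\beta})$, so
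\[ \log\kappa^2\le0.332+\sigma,\qquad
\sigma=2\log(1+e^{-\beta})+a(\beta-a)/l . \]
If $\beta\ge1.65$, then $\sigma<0.352$. Otherwise
\[ \sigma=2\log\big(2\cosh\tfrac\beta2\big)-\frac l4-\frac{3\beta^2}{4l}
\le\log4-\frac l4+\frac{\beta^2(l-3)}{4l}<0.34 . \]
In both cases $\log\kappa^2<\log2$.

Case 2. Assume $|y|\ge1/7$, so that $w\le7.15$. We have
$|X+4|\le1.28\,|q|w(w+2)^2$, which forces $w>3$. It also gives
$\log(\kappa^2/2)\le g-3a^2/l$, where
\[ g=\log\big(1+0.64\,e^{-l}w(w+2)^2\big)+2.02\,e^{-l}(w^2+w-2). \]
Since $lg$ decreases with $l$, it is enough to prove $g<3a^2/l$ for $l=5.44$.
For $w$ in $[3,4]$, $[4,5.4]$, $[5.4,7.15]$ respectively, $g$ is less than
$0.5,\ 0.9,\ 1.48$, whereas $3a^2/l$ exceeds $0.51,\ 0.95,\ 1.5$. \qed

\smallskip
\noindent{\sc Proof of Theorem \ref{thm.asym}.}\; Since $3s=N$, we have
$\gamma^2=3m+7$. For $\alpha\in\Z+\frac12$ let
$\vartheta_\alpha=(-1)^{\alpha-1/2}q^{\alpha^2/2}y^{-\alpha\gamma}$, and put
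\[ \vartheta=\sum_\alpha\vartheta_\alpha,\qquad
\Omega=q^{9/8}\,\Pi^{27}\,(\theta/\sqrt y)^{\gamma^2}\,\frac{(\wp')^m}{\wp''},
\qquad C_\alpha(v)=\int_0^1\frac{\Omega}{\vartheta_\alpha}\,dx . \]
Fix a large $T_0$, independent of $d$. Let $\langle\ \rangle$ denote the mean
over $\operatorname{Re}\tau$ at $T=T_0$. Theorem \ref{thm.closed} says that
\begin{equation}\label{mean}
\delta=(-1)^{s+1}\sideset{}{'}\sum_{0<\alpha\le\gamma/2}
\langle C_\alpha(1/4)\rangle .
\end{equation}
Here $\alpha=k+\frac32$, and the prime gives the term $\alpha=\gamma/2$ (if
present) the weight $\frac12$. The extra terms $\alpha=\frac12$ and
$\alpha=\gamma/2$ are zero, since they ask for a negative power of $p$ or $y$
in $G$.

The function $C_\alpha(v)$ is a step function of $v$. At the height $v_j$ of a
simple zero $z_j$ of $\wp''$, it jumps by a residue $J_{\alpha,j}$, which is
locally holomorphic in $\tau$. Since $\wp'=y\,\theta(y^2)/\theta(y)^4$, on a
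compact set of $\tau$ we have
\begin{equation}\label{jump}
J_{\alpha,j}=O\big(\kappa(\tau,z_j)^m\,e^{\pi T(\alpha-\gamma v_j)^2}\,
|g_2|^{-1/2}\big).
\end{equation}
Indeed, at a zero of $\wp''$ we have $12\wp^2=g_2$ and $\wp'\ne0$. So
$\wp'''=12\wp\wp'$ is comparable to $|g_2|^{1/2}$ there. For the same reason,
$dz_j/d\tau=O(|g_2|^{-1/2})$ for the zeros in a period parallelogram.

\smallskip
\noindent{\bf The modular completion.} We have
$\vartheta=q^{1/8}\Pi^3y^{-\gamma/2}\theta(y^\gamma)$. Hence $\Omega/\vartheta$
is elliptic in $z$, and transforms under $SL_2(\Z)$ with weight
$12-(\gamma^2-1)+3m-4=2$. The function
$\sqrt T\,|\vartheta|^2e^{-2\pi\gamma^2Tv^2}$ is invariant. It follows that
\[ \begin{aligned}
H(\tau)&=\gamma\sqrt{2T}\int_0^1\!\!\int_0^1\Omega\,\overline\vartheta\,
e^{-2\pi\gamma^2Tv^2}\,dx\,dv\\
&=2\sideset{}{'}\sum_{0<\alpha\le\gamma/2}\int_{-\infty}^\infty
C_\alpha(v)\,\gamma\sqrt{2T}\,e^{-2\pi T(\alpha-\gamma v)^2}\,dv
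\end{aligned} \]
has weight $2$. To get the second line, expand $\overline\vartheta$ and use
$C_{\alpha+\gamma}(v+1)=C_\alpha(v)=C_{-\alpha}(-v)$.

Each Gaussian has total mass one. So each integral in the second line equals
$C_\alpha(\alpha/\gamma)$ plus a sum of terms $\pm J_{\alpha,j}$ times the tail
of the Gaussian beyond $v_j$. Such a tail is at most
$e^{-2\pi T(\alpha-\gamma v_j)^2}$.

Let ${\mathcal B}$ be the standard fundamental domain, truncated at $T_0$. By
Lemma \ref{lem.kappa} and compactness, there is a $\lambda$ with
$1<\lambda<\sqrt2$ such that $\kappa(\tau,z_j)\le\lambda$ on ${\mathcal B}$. Only
the Gaussian tails contribute to $\partial H/\partial\bar\tau$. Hence
(\ref{jump}) gives
\[ \partial H/\partial\bar\tau=O(d\,\lambda^m\,|g_2|^{-1})
\quad\text{on }{\mathcal B}. \]
Now $g_2$ has only simple zeros, at the corners of ${\mathcal B}$. So this bound
is integrable, and near the corners $H=O(|g_2|^{-1/2})$ for fixed $d$. Apply
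Stokes' theorem to the invariant form $H\,d\tau$. All edges but the top one
cancel, so $\langle H\rangle=O(d\lambda^m)$. Estimating the tails on the top
edge by (\ref{jump}), we conclude that
\begin{equation}\label{small}
\sideset{}{'}\sum_{0<\alpha\le\gamma/2}\langle C_\alpha(\alpha/\gamma)\rangle
=O(d\,\lambda^m).
\end{equation}
Since $m\sim d^2/3$, terms of this size are absorbed in the stated error.

\smallskip
\noindent{\bf The jumps.} It remains to compare (\ref{mean}) with
(\ref{small}), by adding the jumps between the heights $1/4$ and
$\alpha/\gamma$. For small $q$, the zeros of $\wp''$ with $0\le v\le\frac12$
are $y_*(q)=\sqrt3-2+O(q)$, and points with $y^2=-q\,(1+O(|q|^{1/2}))$. At the
latter, $\kappa=O(|q|^{1/8})$ and $v=\frac12+O(|q|^{1/2})$. They are crossed
only if $v\le\alpha/\gamma\le\frac12$, and then the jump is $O(1)$ by
(\ref{jump}), provided $T_0$ is large.

The jump $J_\alpha(q)$ at $y_*$ is holomorphic on a punctured disc, where
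\[ |J_\alpha(q)|\le c\,|q|^{9/8-\alpha^2/2}\,(2-\sqrt3)^{\alpha\gamma}\,
2^{m/2}\,e^{c\gamma^2|q|} \]
for an absolute constant $c$. It is crossed only if
$|q|^\alpha\ge|y_*|^\gamma$. If moreover $\alpha\ge\gamma/(10T_0)$, the bound
is $O(2^{m/2}e^{-c'\gamma^2})$ with $c'>0$, again because $T_0$ is large. These
terms are negligible.

If $\alpha<\gamma/(10T_0)$, then $y_*$ is crossed for every value of
$\operatorname{Re}\tau$. So the contribution is the constant term of
$J_\alpha$, which is zero for $\alpha=\frac12$. Cauchy's estimate on the circle
$|q|=\alpha^2/\gamma^2$ bounds it by
\[ c\,(\gamma/\alpha)^{\alpha^2-9/4}\,e^{c\alpha^2}\,
(2-\sqrt3)^{\alpha\gamma}\,2^{m/2}. \]
For large $T_0$, the sum of these bounds over
$\frac52\le\alpha<\gamma/(10T_0)$ is
$O\big(d^4(2-\sqrt3)^{5\gamma/2}2^{m/2}\big)$. Finally, $\alpha=\frac32$
contributes
\[ (-1)^{s+1}\Res_{y=\sqrt3-2}\frac{(1+y)^m(1-y)^{11}}{y^{s+1}(1+4y+y^2)}\,dy
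=3^5\,2^s\,(\sqrt3-1)^{3d+18} \]
to $\delta$. This is a constant multiple of $(2-\sqrt3)^{3\gamma/2}2^{m/2}$,
and the theorem follows. \qed

\section{Open problems}
For $r\ge3$ our result is partial, since only finitely many cases with
$(r+2)s=rN$ satisfy (H) for a given $r$. When $4s\ge D^2$, Bogomolov's
inequality no longer supplies the subsheaf used in Proposition
\ref{prop.proper}, and one expects stable bundles of higher rank to enter the
formula. The method says nothing about forms in four or more variables.

It would be useful to have a closed form of Theorem \ref{thm.loc} for
$r\ge2$. For $(2,4,4,10)$ the theorem reduces the question of \cite{Ch} to a
finite sum, which we have not evaluated. The numerical computation in
\cite{ABC} predicts the value $18$.

Finally, we do not know how to deduce from (\ref{main}) the divisibility by
$(d-2)(d-4)/3$ suggested in \cite{HOOS}.

\end{document}
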